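\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand\cX{{\mathcal X}}
\newcommand\cF{{\mathcal F}}
\newcommand\EE{{\mathbb E}}
\newcommand\reals{{\mathbb R}}
\newcommand\Esp{E_{\text{\rm sp}}}
\DeclareMathOperator{\Var}{Var}
\renewcommand\epsilon{\varepsilon}

\begin{document}
\title[Reliability at low rates]{Bounds on the reliability of discrete channels at low rates}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{{\em Date}\/: December 2026. {\em AMS Subject Classification}: Primary 94A24, Secondary 94B65.}

\begin{abstract}
We prove that for every discrete memoryless channel with positive capacity and
vanishing zero-error capacity, the reliability function satisfies
$E(0+)-E(R)=R^{1/2+o(1)}$ as $R\to0$. As a consequence, the straight-line
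bound of Shannon, Gallager and Berlekamp is not tight at any interior point,
for any such channel. The proof uses the spectral method for multivariate
orthogonal polynomials and assumes no symmetry, reversibility or definiteness
of the channel.
\end{abstract}

\maketitle
{\small \tableofcontents}

\section{Introduction}
\subsection{The reliability function}\label{sect:intro}

Let $W$ be a discrete memoryless channel with an input alphabet $\cX$ of size
$q$ and a finite output alphabet. Denote by $P_e(n,R)$ the smallest average
error probability of a code of length $n$ with at least $e^{nR}$ codewords. The
{\em reliability function} of the channel is
  $$
    E(R)=\limsup_{n\to\infty}-\frac1n\ln P_e(n,R).
  $$
At low rates it is governed by the {\em Bhattacharyya distance}
  $$
    d(a,b)=-\ln\sum_y\sqrt{W(y|a)W(y|b)},\qquad a,b\in\cX .
  $$
We assume throughout that $d$ is finite and not identically zero. This is the
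same as saying that the zero-error capacity of $W$ is zero and its capacity is
positive. Put
  $$
    E_*=\max_P\sum_{a,b}P(a)P(b)d(a,b),
  $$
where $P$ runs over the probability distributions on $\cX$, and call a
maximizing $P$ {\em optimal}. Since the 1960s the function $E(R)$ has been known
above the critical rate and at one further point.

\begin{theorem}\label{thm:zero}
{\rm (Gallager \cite{gal65}; Shannon, Gallager and Berlekamp \cite{sgb67}).}
$\lim_{R\to0}E(R)=E_*.$
\end{theorem}

We are interested in how fast $E(R)$ falls from this value. Gallager's
expurgated bound shows that the difference $E_*-E(R)$ is $O(\sqrt R)$. For an
arbitrary channel, the best converse known to us near $R=0$ is the straight-line
bound of \cite{sgb67}, which shows only that the difference is at least of order
$R$. It has thus been open whether the slope of $E(R)$ at zero is always
infinite, and whether the straight line can be the true exponent of some channel.

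More is known for special channels. McEliece and Omura \cite{mce77a} applied the
linear programming bound of \cite{mce77} to channels with two inputs, where it
gives a difference of order at least $\sqrt{R/\ln(1/R)}$. For the binary
symmetric channel (BSC) this was refined by Litsyn \cite{lit99}, Barg and McGregor
\cite{bar05}, and others. Blahut \cite{bla77} introduced bounds of Elias type for
larger alphabets; see Dalai \cite{dal15} for extensions and a discussion of
their scope. Such bounds are linear in $R$ near zero already for the BSC. The
recent improvements \cite{ope26,alr26,sal26} of the classical linear programming
bounds concern the Hamming space and the sphere, and do not by themselves
enlarge the class of channels that can be treated.

There are two obstacles in the general case. First, the probability of confusing
two codewords is not determined by their distance. For instance, let
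$\cX={\mathbb Z}_3$, $W(a|a)=1-p$ and $W(a+1|a)=p<1/2$. The words $x$ and
$x+(1,\dots,1)$ have Bhattacharyya coefficient $(p(1-p))^{n/2}$, yet they can be
told apart with error probability $p^n$. The proof of Theorem~\ref{thm:zero}
excludes such pairs by looking at typical pairs of a subcode, whereas the close
pairs found by linear programming may be exponentially rare. Second, $d$ need
not be a squared Euclidean distance, so correlated codewords need not be close.

In this paper we overcome both obstacles. We prove that for every channel and
all sufficiently small $R>0$,
  \begin{equation}\label{eq:main}
     E_*\big(1-\sqrt{2R}\,\big)\le E(R)\le
     E_*\Big(1-\frac{\sqrt R}{20\,q^{5/2}\ln(1/R)}\Big).
  \end{equation}
The left inequality is the expurgated bound and the right one is our main
result (Theorem~\ref{thm:main}). Together they determine the order of
$E_*-E(R)$ up to a logarithmic factor, which we are not able to remove. It also
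follows that the straight-line bound is never tight (Corollary~\ref{cor:line}).

Our starting point is the spectral method \cite{bac06,bar06} in the multivariate
form that Barg and Purkayastha \cite{bar09} developed for the ordered Hamming
space. They write the distance as a linear function of several variables,
truncate the operator of multiplication by it to a set of shapes, square a
Perron eigenfunction, and estimate the eigenvalue on vectors supported near one
shape. A general input alphabet carries no association scheme, so in
Section~\ref{sect:poly} we follow these steps with Gegenbauer polynomials in
place of Krawtchouk polynomials. In Section~\ref{sect:pairs} we solve a second,
nonlinear eigenvalue problem, this time on the code. It turns the polynomial
into a distribution on pairs of codewords to which neither obstacle applies.
The bound \eqref{eq:main} is proved in Section~\ref{sect:general}. In
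Section~\ref{sect:nnd} we sharpen it for nonnegative definite channels, where
a single channel constant appears in both the upper and the lower estimate.

\subsection{Notation}

A code is a list of words of $\cX^n$. Repetitions are allowed, and $x\ne x'$
means that $x$ and $x'$ are different entries of the list. A sequence of codes
$C_n$, with $n$ running over an infinite set of lengths, has {\em rate at least}
$R$ if $\liminf n^{-1}\ln|C_n|\ge R$. Distributions on $\cX$ are column vectors,
and $J$ is the all-one matrix. For a $q\times q$ matrix $k$ we write
  $$
     k[x,x']=\frac1n\sum_{i=1}^n k(x_i,x_i').
  $$

A {\em kernel} on a code $C$ is a Hermitian matrix indexed by $C$, and PSD stands
for positive semidefinite. We will often use the facts that entrywise products
and exponentials of PSD kernels are PSD, and that the entries of a PSD kernel
have a nonnegative sum. A real symmetric matrix $N$ is {\em copositive} if
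$y^TNy\ge0$ for all vectors $y\ge0$. Taking $P$ uniform on two letters shows that
$0\le d\le 2E_*$. Hence the matrix
  \begin{equation}\label{eq:M}
      M=J-d/E_*
  \end{equation}
has unit diagonal and entries in $[-1,1]$. It is copositive by the definition of
$E_*$. Finally, for $\tau\ge0$ let
  $$
    \psi(\tau)=(1+\tau)\ln(1+\tau)-\tau\ln\tau,\qquad
    \sigma(\tau)=\frac{2\sqrt{\tau(1+\tau)}}{1+2\tau}.
  $$
The function $\psi$ is increasing and concave. As $\tau\to0$, we have
$\psi(\tau)\sim\tau\ln(1/\tau)$ and $\sigma(\tau)\sim2\sqrt\tau$.

\section{Bounds on the Reliability Function}

This section collects the known results that we need, in a form suited to our
argument.

\subsection{Existence bounds}
The expurgated bound \cite{gal65} states that for every $P$ and every $\rho\ge1$,
  \begin{equation}\label{eq:ex}
     E(R)\ge-\rho\ln\sum_{a,b}P(a)P(b)e^{-d(a,b)/\rho}-\rho R.
  \end{equation}
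Let $P$ be optimal. Under $P\times P$ the variable $d(a,b)$ has mean $E_*$ and
lies in $[0,2E_*]$. By Hoeffding's lemma, the right-hand side of \eqref{eq:ex} is
at least $E_*-E_*^2/(2\rho)-\rho R$. The choice $\rho=E_*/\sqrt{2R}$ gives the left
inequality in \eqref{eq:main} for $R\le E_*^2/2$.

Let $V$ be the smallest variance of $d(a,b)$ under $P\times P$ among the optimal
$P$. It is positive because $d(a,a)=0<E_*$. Expanding \eqref{eq:ex} in powers of
$1/\rho$ and taking $\rho=\sqrt{V/(2R)}$, we get
  \begin{equation}\label{eq:exV}
      E(R)\ge E_*-\sqrt{2VR}-O(R).
  \end{equation}

\subsection{Nonexistence bounds}

\subsubsection{Straight-line bound}
Let $\Esp$ be the sphere-packing exponent of the channel.
\begin{theorem}\label{thm:line} {\rm \cite[Part I]{sgb67}}
If $0<R_1<R_2$, $\Esp(R_2)<\infty$ and $0<\lambda<1$, then
  $$
    E((1-\lambda)R_1+\lambda R_2)\le(1-\lambda)E(R_1)+\lambda\Esp(R_2).
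  $$
\end{theorem}
Letting $R_1\to0$, we see that $E(R)$ does not exceed any chord drawn from
$(0,E_*)$ to the sphere-packing curve. The lowest such chord is the straight-line
bound.

\subsubsection{A bound from two codewords}
For $a,b\in\cX$ define a distribution on the outputs and a number by
  $$
    T_{ab}(y)=e^{d(a,b)}\sqrt{W(y|a)W(y|b)},\qquad
    \alpha(a,b)=\sum_{y:\,T_{ab}(y)>0}T_{ab}(y)\ln\frac{W(y|a)}{W(y|b)}.
  $$
The matrix $\alpha$ is antisymmetric. The channel is called {\em pairwise
reversible} if $\alpha=0$.

Say that a number $\delta$ is {\em forced at rate $R$} if every sequence of codes
of rate at least $R$ has a subsequence along which there are codewords $x\ne x'$
in $C_n$ with
  $$
     \alpha[x,x']\to0,\qquad \limsup d[x,x']\le\delta .
  $$
The following is a variant of the two-codeword bound of \cite{sgb67}.

\begin{lemma}\label{lemma:two}
If $\delta$ is forced at rate $R>0$, then $E(R)\le\delta$.
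\end{lemma}
\begin{proof}
Every output word lies outside the decoding region of $x$ or outside that of
$x'$. Hence the error probabilities of $x$ and $x'$ add up to at least
  $$
    \sum_y\min\{W^n(y|x),W^n(y|x')\}=e^{-nd[x,x']}\,\EE e^{-|Z|/2}.
  $$
Here $Z=\sum_i\ln (W(Y_i|x_i)/W(Y_i|x_i'))$, and the $Y_i$ are independent with
distributions $T_{x_ix_i'}$. We have $\EE Z=n\alpha[x,x']$ and $\Var Z=O(n)$. By
Jensen's inequality the above sum is at least
  $$
    \exp\Big(-nd[x,x']-\frac n2|\alpha[x,x']|-O(\sqrt n)\Big).
  $$
Now take optimal codes along a sequence of lengths that attains $E(R)$. In each
code keep the codewords whose error probability is at most $2P_e(n,R)$. At least
half of them remain, so along a subsequence
$4P_e(n,R)\ge e^{-n(\delta+o(1))}$.
\end{proof}

\subsubsection{Typical pairs}
The next lemma uses the pinning argument of Montanari \cite{mon08} and
Raghavendra and Tan \cite{rag12}. It takes the place of the subcode extraction in
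the known proofs of Theorem~\ref{thm:zero}; cf.\ \cite{sgb67,bon22}.

\begin{lemma}\label{lemma:pin}
Every sequence of codes $C_n$ has subcodes $C_n'$ of size $e^{-o(n)}|C_n|$ with
the following properties. Let $X,X'$ be independent and uniform on $C_n'$, and
let $P_i$ be the distribution of $X_i$.

{\rm (a)} If the functions $h_i:\cX\to\reals$ are bounded uniformly in $i$ and
$n$, then the variance of $n^{-1}\sum_ih_i(X_i)$ tends to $0$.

{\rm (b)} For every fixed real matrix $k$, the variance of $k[X,X']$ tends to $0$.
\end{lemma}
\begin{proof}
Let $Y$ be uniform on $C_n$ and let $K=\lceil\ln n\rceil$. For any indices
$i,j_1,\dots,j_K$ the chain rule gives
  $$
     \sum_{s=1}^K I(Y_i;Y_{j_s}\mid Y_{j_1},\dots,Y_{j_{s-1}})\le\ln q .
  $$
Averaging over the indices, we find a set $T$ of fewer than $K$ coordinates such
that $n^{-2}\sum_{i,j}I(Y_i;Y_j|Y_T)\le(\ln q)/K$. With probability at least
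$1/2$, the value of $Y_T$ is such that the same average, conditioned on this
value, is at most $2(\ln q)/K$. One of these values has probability at least
$q^{-K}/2$. Let $C_n'$ consist of the codewords that take it on $T$.

If $P_{ij}$ is the distribution of $(X_i,X_j)$, then by Pinsker's inequality
  $$
    n^{-2}\sum_{i,j}\|P_{ij}-P_i\times P_j\|_1\to0 .
  $$
Both variances are averages over $i,j$ of covariances of size
$O(\|P_{ij}-P_i\times P_j\|_1)$.
\end{proof}

Since $P_i^T\alpha P_i=0$, in a sequence of codes of positive rate these subcodes
contain pairs $x\ne x'$ with
  \begin{equation}\label{eq:typical}
     \alpha[x,x']=o(1),\qquad M[x,x']=\frac1n\sum_iP_i^TMP_i+o(1).
  \end{equation}
As $M$ is copositive, $E_*$ is forced at every positive rate. This is the converse
part of Theorem~\ref{thm:zero}.

\section{Multivariate Gegenbauer Polynomials}\label{sect:poly}

Let $Z_0=1,Z_1,Z_2,\dots$ be the Gegenbauer polynomials of the unit sphere
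$S^{n-1}$, $n\ge3$. We take them to have positive leading coefficients and to be
orthonormal for the distribution of the inner product of two independent uniform
points. For a {\em shape} $f=(f_1,\dots,f_r)$ of nonnegative integers put
  $$
     K_f(t)=\prod_{j=1}^rZ_{f_j}(t_j),\qquad t=(t_1,\dots,t_r).
  $$
These polynomials are orthonormal for the product measure. Call a polynomial
{\em positive definite} if it is a nonnegative combination of the $K_f$.

\subsection{Properties of the polynomials $K_f$}
The following facts are classical for $r=1$ \cite{del77,kab78}, and they pass to
products at once.

\medskip
(i) ({\em Addition formula}) Suppose that unit vectors
$u_1(x),\dots,u_r(x)\in S^{n-1}$ are assigned to each word $x$ of a code, and let
  \begin{equation}\label{eq:t}
     t(x,x')=\big(\langle u_j(x),u_j(x')\rangle\big)_{j=1}^r .
  \end{equation}
If $G$ is a positive definite polynomial, then the kernel $G(t(x,x'))$ is PSD.

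\medskip
(ii) ({\em Linearization}) A product of positive definite polynomials is positive
definite.

\medskip
(iii) ({\em Three-term relation}) Let $e_j$ be the $j$th unit shape. Then
  $$
    t_jK_f=a_{f_j}K_{f+e_j}+a_{f_j-1}K_{f-e_j},\qquad
    a_k=\sqrt{\frac{(k+1)(k+n-2)}{(2k+n)(2k+n-2)}},
  $$
where the second term is absent if $f_j=0$.

\medskip
(iv) ({\em Dimension}) The sum $\sum_{k\le\kappa}Z_k(1)^2$ is the dimension of the
space of polynomial functions of degree at most $\kappa$ on $S^{n-1}$. It is
therefore at most $\binom{n+\kappa}\kappa\le e^{n\psi(\kappa/n)}$.

\subsection{The truncated operator}
The exponents in the next theorem are those of Kabatiansky and Levenshtein
\cite{kab78}; products of spheres were studied in \cite{bac08}. We follow the
method of \cite{bar09}, which supplies the positivity properties in the form that
we need.

\begin{theorem}\label{thm:poly}
Fix $\tau_1,\dots,\tau_r>0$. Let $n$ be large and let
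$\Lambda(t)=\sum_j\lambda_jt_j$, where $\lambda_j\ge0$. There exist a polynomial
$G\ge0$ and a number $\theta$ such that

{\rm (a)} $G-1$ and $(\Lambda-\theta)G$ are positive definite;

{\rm (b)} $G(1,\dots,1)\le\exp\big(n\sum_j\psi(\tau_j)\big)$;

{\rm (c)} $\theta\ge\sum_j\lambda_j(\sigma(\tau_j)-o(1))$, where $o(1)$ does not
depend on the $\lambda_j$.
\end{theorem}
\begin{proof}
Let $\kappa_j=\lfloor\tau_jn\rfloor$ and $\cF=\{f:f_j\le\kappa_j\text{ for all }j\}$.
Let $S$ be the operator on the span of $\{K_f,f\in\cF\}$ that multiplies by
$\Lambda$ and then projects orthogonally back to this span. By (iii), its matrix
is symmetric and nonnegative. Its largest eigenvalue $\theta$ thus has an
eigenfunction $g=\sum_{f\in\cF}g_fK_f$ with $g_f\ge0$ and $\sum g_f^2=1$. Put
$G=g^2$.

By (ii), $G$ is positive definite, and its coefficient of $K_0=1$ is $\|g\|^2=1$.
By (iii), $(\Lambda-\theta)g$ is a nonnegative combination of the $K_f$ with
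$f\notin\cF$. Multiplying it by $g$ completes the proof of (a). Part (b) follows
from (iv) and the Cauchy-Schwarz inequality.

For (c), let $\ell=\lfloor\sqrt n\rfloor$ and let $y$ be the indicator vector of the
shapes with $\kappa_j-\ell<f_j\le\kappa_j$ for all $j$. Then
  $$
     \theta\ge\frac{y^TSy}{y^Ty}=\sum_{j=1}^r\frac{2\lambda_j}\ell
         \sum_{k=\kappa_j-\ell+1}^{\kappa_j-1}a_k ,
  $$
and $2a_k\to\sigma(\tau_j)$ uniformly over the range of the inner sum.
\end{proof}

\section{A Distribution on Pairs of Codewords}\label{sect:pairs}

In a linear programming bound one sums $(\Lambda-\theta)G$ over all pairs of
codewords. The sum remains nonnegative if we insert any PSD kernel as an extra
factor. We use this freedom twice. One factor makes $\alpha[x,x']$ negligible. The
other limits the probability that both codewords fall into a given small set.

The first device is modeled on the perturbations that make overlaps concentrate
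and become symmetric in the theory of spin glasses; cf.\ Panchenko \cite{pan18}.
The second is an $\ell^s$ analogue of the Perron vector; cf.\ Boyd \cite{boy74}.

\begin{theorem}\label{thm:pairs}
Let $C_n$ be a sequence of codes of rate at least $R$. For each $n$, let
$t(x,x')$ be as in \eqref{eq:t} and let $\Lambda(t)=\sum_j\lambda_jt_j$,
$\lambda_j\ge0$. Fix $0<\beta\le1$ and $\tau_1,\dots,\tau_r>0$ with
  $$
      \sum_j\psi(\tau_j)<\beta R .
  $$
Then for large $n$ there is a distribution $\pi$ on $C_n\times C_n$ that is a PSD
kernel and has the following properties, where $(X,X')\sim\pi$.

{\rm (a)} $\EE\,\Lambda(t(X,X'))\ge\sum_j\lambda_j(\sigma(\tau_j)-o(1))$.

{\rm (b)} $\Pr(X\in A,\,X'\in A)\le\Pr(X\in A)^{2-\beta}$ for every
$A\subset C_n$.

{\rm (c)} $\Pr(X=X')\to0$.

{\rm (d)} $\alpha[X,X']\to0$ in probability.
\end{theorem}
\begin{proof}
I. We begin with the construction of $\pi$. Take $G$ and $\theta$ from
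Theorem~\ref{thm:poly} and write $G(x,x')$ for $G(t(x,x'))$. Let $\gamma$ be the
operator norm of $\alpha$. The complex matrix $k=J+\gamma I+{\rm i}\alpha$ is
Hermitian and PSD. Therefore the kernels
  $$
      z=k[x,x'],\qquad u=\operatorname{Re}z=\frac{z+\bar z}2,\qquad v=z\bar z
  $$
are PSD. We have $\operatorname{Im}z=\alpha[x,x']$ and $1\le u,v\le B$, where
$B=\max_{a,b}|k(a,b)|^2$.

Let $s=2/(2-\beta)\in(1,2]$. For a pair $m=(m_1,m_2)$ of nonnegative integers put
$G_m=G\,e^{m_1u+m_2v}$, and define $F(m)$ by
  \begin{equation}\label{eq:F}
    e^{F(m)}=\max\Big\{\sum_{x,x'}w(x)w(x')G_m(x,x'):\
          w\ge0,\ \sum_xw(x)^s=1\Big\}.
  \end{equation}
Since $G-1$ is PSD and $G_m\ge G$ entrywise, the constant function $w$ shows that
  \begin{equation}\label{eq:Flow}
      e^{F(m)}\ge|C_n|^{2-2/s}=|C_n|^\beta .
  \end{equation}
The increments $F(m+e_j)-F(m)$ lie in $[0,B]$. Consider the second differences
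  $$
     D_j(m)=F(m+e_j)-2F(m)+F(m-e_j),\qquad j=1,2,
  $$
and let $\ell=\lfloor\sqrt n\rfloor$. The sum of $D_j(m)$ over $m_j=1,\dots,\ell$
telescopes and is at most $B$. Hence there is an $m\in\{1,\dots,\ell\}^2$ with
  \begin{equation}\label{eq:flat}
      D_1(m)+D_2(m)\le2B/\ell .
  \end{equation}
Fix this $m$ and a maximizer $w$ in \eqref{eq:F}, and set
  $$
      \pi(x,x')=e^{-F(m)}w(x)w(x')G_m(x,x').
  $$
This is a probability distribution, and it is the product of $G$ and a PSD
kernel. By Theorem~\ref{thm:poly}(a), both $\pi$ and $(\Lambda-\theta)\pi$ are PSD.
Summing the entries of the latter gives $\EE\Lambda\ge\theta$, and (a) follows
from Theorem~\ref{thm:poly}(c).

II. On the support of $w$, the Lagrange condition for \eqref{eq:F} says that
$\sum_{x'}G_m(x,x')w(x')$ is proportional to $w(x)^{s-1}$. Consequently
$\Pr(X=x)=w(x)^s$ for all $x$. Apply the definition \eqref{eq:F} to the
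restriction of $w$ to $A$, suitably normalized. We obtain
  $$
     \pi(A\times A)\le\Big(\sum_{x\in A}w(x)^s\Big)^{2/s}=\Pr(X\in A)^{2-\beta},
  $$
which is (b). Further, $\sum w(x)^2\le\sum w(x)^s=1$. By \eqref{eq:Flow},
  $$
     \Pr(X=X')\le G(1,\dots,1)\,e^{2B\ell}\,|C_n|^{-\beta}.
  $$
The right-hand side tends to $0$ by Theorem~\ref{thm:poly}(b), which proves (c).

III. The function $w$ is admissible in \eqref{eq:F} for $m\pm e_1$ as well, so
$\EE e^{\pm u}\le e^{F(m\pm e_1)-F(m)}$. If $u'$ is an independent copy of $u$,
then
  $$
     1+\Var u\le\EE\cosh(u-u')=\EE e^u\,\EE e^{-u}\le e^{D_1(m)} .
  $$
In the same way $1+\Var v\le e^{D_2(m)}$. By \eqref{eq:flat}, both variances tend
to $0$.

Suppose that (d) fails. Since $\alpha[X,X']^2=v-u^2$, there is then a subsequence
along which $u\to u_0\ge1$ and $|\alpha[X,X']|\to a>0$ in probability. Write
$u_0+{\rm i}a=\rho e^{{\rm i}\phi}$, where $0<\phi<\pi/2$. The variable $z$ is
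bounded, so $\EE\operatorname{Re}z^j\to\rho^j\cos j\phi$ for every fixed $j$. The
limit is negative for the least $j$ with $j\phi>\pi/2$. On the other hand,
$\EE z^j$ is the sum of the entries of a PSD kernel, namely the entrywise product
of $\pi$ and $j$ copies of $z$. This contradiction proves (d).
\end{proof}

By (c) and (d), there are $\epsilon_n\to0$ such that the event
$\{X\ne X',\,|\alpha[X,X']|\le\epsilon_n\}$ has probability tending to $1$. As $d$
is bounded, the codes contain pairs $x\ne x'$ with
  \begin{equation}\label{eq:extract}
      \alpha[x,x']=o(1),\qquad d[x,x']\le\EE\,d[X,X']+o(1).
  \end{equation}
It remains to estimate this expectation.

\section{A Bound for Arbitrary Channels}\label{sect:general}

\subsection{The bound}

\begin{theorem}\label{thm:bound}
Let $0<\tau\le1/2$ and $R>\psi(\tau)\ln(1/\tau)/\ln(1+1/q)$. Then
  $$
     E(R)\le E_*(1-\mu),\qquad\text{where}\quad
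       \mu=\frac{\sigma(\tau)}{32q^2}-\frac{5q\tau}2 .
  $$
\end{theorem}

The plan is to take a rank-one PSD matrix out of $M$ in every coordinate in such a
way that the remainder is still copositive. The spectral method gives a gain on
the rank-one part. Property (b) of Theorem~\ref{thm:pairs} will show that the
remainder cannot cancel this gain. These two steps rest on the following lemmas.

\begin{lemma}\label{lemma:split}
For every distribution $P$ on $\cX$ there is a function $h:\cX\to[-2,2]$ with
$\sum_bP(b)h(b)^2\ge1/(4q)$ such that the matrix
  $$
    N(b,b')=M(b,b')+(MP)(b)+(MP)(b')+P^TMP-\frac{h(b)h(b')}{2q}
  $$
is copositive. The entries of $N$ are at most $5$ in absolute value.
\end{lemma}
\begin{proof}
Choose a letter $a$ with $P(a)\ge1/q$. Let $c=(MP)(a)$ and $h(b)=M(a,b)+c$. Then
$|h|\le2$, and so $|N|\le4+2/q\le5$. We have $h(a)=1+c$, and the mean of $h$ under
$P$ is $2c$. If $c\ge-1/2$, then $\sum P(b)h(b)^2\ge P(a)/4$. Otherwise this sum is
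at least $4c^2>1$.

Now let $p\ge0$ be a vector, which we may normalize to have sum $1$. Put $y=p+P$
and $\xi=(My)(a)$. Then
  $$
      p^TNp=y^TMy-\frac{\xi^2}{2q}.
  $$
Since $|\xi|\le2$ and $y(a)\ge1/q$, the vector $y'$ obtained from $y$ by
subtracting $\xi/(2q)$ from its entry $y(a)$ is nonnegative. The matrix $M$ is
copositive and $M(a,a)=1$, so
  $$
     0\le y'^TMy'=y^TMy-\frac{\xi^2}q+\frac{\xi^2}{4q^2}\le p^TNp .\qedhere
  $$
\end{proof}

The duality between copositive matrices and mixtures of product distributions
was used for Plotkin-type bounds by Wang, Budkuley, Bogdanov and Jaggi
\cite{wan19}. A distribution on $\cX\times\cX$ that is merely PSD need not be such
a mixture. The next lemma shows that it nearly is one if its diagonal is small.

\begin{lemma}\label{lemma:cp}
Let $0<\tau\le1/2$ and $\beta=\ln(1+1/q)/\ln(1/\tau)$. Let $Q$ be a distribution
on $\cX\times\cX$ that is a PSD matrix, with marginal $p$, and suppose that
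$Q(a,a)\le p(a)^{2-\beta}$ for all $a$. If $N$ is copositive and $|N|\le5$, then
  $$
      \sum_{a,b}Q(a,b)N(a,b)\ge-10q\tau .
  $$
\end{lemma}
\begin{proof}
The matrix $\Delta=Q-pp^T$ is PSD, because $y^T\Delta y=\tilde y^TQ\tilde y$, where
$\tilde y(a)=y(a)-p^Ty$. Let $T=\{a:p(a)\ge\tau\}$, and indicate restriction to $T$
by a subscript. For $a\in T$,
  $$
     \Delta(a,a)\le p(a)^2(\tau^{-\beta}-1)=p(a)^2/q .
  $$
Write $\Delta_T=\sum_{j=1}^qy_jy_j^T$. Then $|y_j(a)|\le p(a)/\sqrt q$, so the
vectors $p_T\pm\sqrt q\,y_j$ are nonnegative. Moreover,
  $$
    Q_T=\frac1{2q}\sum_{j=1}^q\sum_\pm(p_T\pm\sqrt q\,y_j)(p_T\pm\sqrt q\,y_j)^T .
  $$
Thus the pairs in $T\times T$ make a nonnegative total contribution to the sum.
The other pairs have total probability at most $2q\tau$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bound}]
By Lemma~\ref{lemma:two}, it is enough to show that $E_*(1-\mu)$ is forced at rate
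$R$. Take a sequence of codes of rate at least $R$, and let $C_n'$ and $P_i$ be
as in Lemma~\ref{lemma:pin}. Let $h_i$ and $N_i$ be given by
Lemma~\ref{lemma:split} for $P=P_i$. After passing to a subsequence, we may assume
that
  $$
     \frac1n\sum_iP_i^TMP_i\to\mu_0,\qquad
     \frac1n\sum_i\sum_bP_i(b)h_i(b)^2\to\nu\ge\frac1{4q}.
  $$
If $\mu_0\ge\mu$, the pairs \eqref{eq:typical} have the required properties.
Assume from now on that $\mu_0<\mu$.

By Lemma~\ref{lemma:pin}(a) and Chebyshev's inequality, there is a subcode $C_n''$
that contains at least half of $C_n'$ and on which, uniformly in $x$,
  \begin{equation}\label{eq:const}
     \frac1n\sum_i(MP_i)(x_i)=\mu_0+o(1),\qquad
     \frac1n\sum_ih_i(x_i)^2=\nu+o(1).
  \end{equation}
For $x\in C_n''$, let $u_1(x)\in S^{n-1}$ be the unit vector in the direction of
$(h_1(x_1),\dots,h_n(x_n))$, and let $t(x,x')=\langle u_1(x),u_1(x')\rangle$. The
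definition of $N_i$ and \eqref{eq:const} give, uniformly in $x,x'\in C_n''$,
  \begin{equation}\label{eq:dec}
     M[x,x']=\frac\nu{2q}\,t(x,x')-3\mu_0+\frac1n\sum_iN_i(x_i,x_i')+o(1).
  \end{equation}

Let $\beta$ be as in Lemma~\ref{lemma:cp}. Then $\beta<1$, and $\psi(\tau)<\beta R$
by assumption. Apply Theorem~\ref{thm:pairs} to $C_n''$ with $r=1$ and
$\Lambda(t)=t$. The distribution of $(X_i,X_i')$ is a PSD matrix because $\pi$ is
PSD. It satisfies the hypothesis of Lemma~\ref{lemma:cp} by
Theorem~\ref{thm:pairs}(b) with $A=\{x:x_i=a\}$. Hence
$\EE N_i(X_i,X_i')\ge-10q\tau$ for every $i$. Taking expectations in
\eqref{eq:dec} and using Theorem~\ref{thm:pairs}(a), we find
  $$
    \EE M[X,X']\ge\frac{\sigma(\tau)}{8q^2}-3\mu_0-10q\tau-o(1)
       =4\mu-3\mu_0-o(1)\ge\mu-o(1).
  $$
Since $d=E_*(J-M)$, the pairs \eqref{eq:extract} have the required properties.
\end{proof}

\subsection{Asymptotic estimate}

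\begin{theorem}\label{thm:main}
For every $q\ge2$ there is an $R_q>0$ with the following property. For every
channel with $q$ inputs, positive capacity and zero-error capacity zero,
  $$
     E(R)\le E_*\Big(1-\frac{\sqrt R}{20\,q^{5/2}\ln(1/R)}\Big),
       \qquad0<R\le R_q .
  $$
In particular, $E_*-E(R)=R^{1/2+o(1)}$ as $R\to0$.
\end{theorem}
\begin{proof}
Take $\tau=2R/(3q\ln^2(1/R))$. As $R\to0$,
  $$
     \psi(\tau)\ln(1/\tau)\sim\frac{2R}{3q},
     \qquad\text{while}\qquad
     \ln\Big(1+\frac1q\Big)\ge\frac{2\ln(3/2)}q>\frac{0.8}q .
  $$
So Theorem~\ref{thm:bound} applies for small $R$, with
  $$
     \mu\sim\frac{\sqrt\tau}{16q^2}
       =\frac{\sqrt{2/3}}{16}\cdot\frac{\sqrt R}{q^{5/2}\ln(1/R)} .
  $$
We have $\sqrt{2/3}/16>1/20$, and these estimates depend on the channel only
through $q$. The last claim follows on comparing with \eqref{eq:exV}.
\end{proof}

\begin{corollary}\label{cor:line}
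Let $R_2>0$ and $\Esp(R_2)<\infty$. Then for all $0<R<R_2$,
  $$
      E(R)<\Big(1-\frac R{R_2}\Big)E_*+\frac R{R_2}\Esp(R_2).
  $$
\end{corollary}
\begin{proof}
Denote the right-hand side by $L(R)$. By Theorem~\ref{thm:main}, $E(R_1)<L(R_1)$
for all small $R_1>0$. Choose such an $R_1<R$ and apply Theorem~\ref{thm:line}.
\end{proof}

{\em Remarks.} 1. Only three properties of $d$ were used: it is symmetric,
nonnegative and zero on the diagonal. Thus for any such function $d\not\equiv0$,
codes in which all pairs satisfy $d[x,x']\ge(1-\epsilon)E_*$ have asymptotic rate
$O(\epsilon^2\ln^2(1/\epsilon))$ as $\epsilon\to0$. The Gilbert-Varshamov argument
gives codes of rate $\Omega(\epsilon^2)$.

2. The inequalities \eqref{eq:main} also hold for classical-quantum channels
$a\mapsto\rho_a$ in finite dimension, with
$d(a,b)=-\ln\operatorname{tr}\sqrt{\rho_a}\sqrt{\rho_b}$ finite and not identically
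zero. The expurgated bound \eqref{eq:ex} for such channels is due to Holevo
\cite{hol00}. In the converse, the channel enters only through
Lemma~\ref{lemma:two}. Let $(s_k,\phi_k)$ and $(s_l',\phi_l')$ be the eigenvalues
and eigenvectors of $\rho_a$ and $\rho_b$. Replace $W(\cdot|a)$ and $W(\cdot|b)$ by
the distributions
  $$
     s_k|\langle\phi_k,\phi_l'\rangle|^2\quad\text{and}\quad
     s_l'|\langle\phi_k,\phi_l'\rangle|^2
  $$
on the pairs $(k,l)$. Their Bhattacharyya distance is $d(a,b)$, and $\alpha$ is
again antisymmetric. By Nussbaum and Szko{\l}a \cite{nus09}, the first inequality
in the proof of Lemma~\ref{lemma:two} remains true with an extra factor $1/2$.

\section{The Case of Nonnegative Definite Channels}\label{sect:nnd}

A channel is {\em nonnegative definite} \cite{jel68} if $y^Tdy\le0$ whenever the
entries of $y$ sum to zero. Examples are all channels with two inputs and the
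ternary channel of Section~\ref{sect:intro}. For this class the second obstacle
disappears. We can then take $\beta=1$ and use several variables at once, one for
each eigenvalue of the distance matrix.

For a distribution $P$ define
  $$
     \Gamma_P(a,b)=(dP)(a)+(dP)(b)-P^TdP-d(a,b).
  $$
This matrix is PSD, since $y^T\Gamma_Py=-\tilde y^Td\tilde y$ for
$\tilde y=y-(\sum_ay(a))P$. Let $\lambda_1(P)\ge\dots\ge\lambda_q(P)\ge0$ be the
eigenvalues of the matrix $\sqrt{P(a)}\,\Gamma_P(a,b)\sqrt{P(b)}$. They depend
continuously on $P$.

\begin{theorem}\label{thm:nnd}
For a nonnegative definite channel and every $R>0$,
  \begin{equation}\label{eq:nnd}
     E(R)\le\sup_P\;\inf_{\substack{\tau_j\ge0\\ \sum_j\psi(\tau_j)<R}}
        \Big\{P^TdP-\sum_{j=1}^q\lambda_j(P)\sigma(\tau_j)\Big\}.
  \end{equation}
As $R\to0$, with $V$ as in \eqref{eq:exV},
  \begin{equation}\label{eq:nndV}
     (2-o(1))\sqrt{\frac{VR}{\ln(1/R)}}\le E_*-E(R)\le\sqrt{2VR}+O(R).
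  \end{equation}
\end{theorem}
\begin{proof}
Take a sequence of codes of rate at least $R$. There are at most $(n+1)^q$
compositions. Passing to subcodes and to a subsequence, we may therefore assume
that all words of $C_n$ have the same composition $P_n$ and that $P_n\to P$. On the
support of $P_n$ the spectral decomposition gives
  $$
     \Gamma_{P_n}(a,b)=\sum_j\lambda_j(P_n)\varphi_j(a)\varphi_j(b),\qquad
       \sum_aP_n(a)\varphi_j(a)^2=1,
  $$
where we put $\varphi_j=1$ if $\lambda_j(P_n)=0$. For $x\in C_n$ the vectors
$u_j(x)=n^{-1/2}(\varphi_j(x_1),\dots,\varphi_j(x_n))$ have unit length, and
  $$
     d[x,x']=P_n^TdP_n-\Lambda(t(x,x')),\qquad
       \Lambda(t)=\sum_j\lambda_j(P_n)t_j .
  $$
Fix $\tau_j>0$ with $\sum\psi(\tau_j)<R$, and apply Theorem~\ref{thm:pairs} with
$r=q$ and $\beta=1$. The pairs \eqref{eq:extract} satisfy
  $$
     \limsup d[x,x']\le P^TdP-\sum_j\lambda_j(P)\sigma(\tau_j).
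  $$
By continuity, the infimum in \eqref{eq:nnd} does not change if we require
$\tau_j>0$. So every number greater than the right-hand side of \eqref{eq:nnd} is
forced at rate $R$, and Lemma~\ref{lemma:two} proves \eqref{eq:nnd}.

The right inequality in \eqref{eq:nndV} is \eqref{eq:exV}. For the left one, put
  $$
     V(P)=\sum_j\lambda_j(P)^2=\sum_{a,b}P(a)P(b)\Gamma_P(a,b)^2 .
  $$
If $P$ is optimal, then $dP$ equals $E_*$ on the support of $P$, and so
$\Gamma_P=E_*J-d$ there. In this case $V(P)$ is the variance of $d$ under
$P\times P$, and $V(P)\ge V$. Fix $0<\epsilon<1$. By compactness there is a $c>0$
such that every $P$ satisfies $P^TdP\le E_*-c$ or $V(P)\ge(1-\epsilon)V$.

In the first case take all $\tau_j=0$. In the second case take
  $$
     \tau=\frac{(1-\epsilon)R}{\ln(1/R)},\qquad
     \tau_j=\frac{\lambda_j(P)^2}{V(P)}\,\tau .
  $$
By concavity, $\sum_j\psi(\tau_j)\le q\psi(\tau/q)$, which is less than $R$ for
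small $R$. Moreover,
  $$
     \sum_j\lambda_j(P)\sigma(\tau_j)\ge\frac{2}{1+2\tau}\sum_j\lambda_j(P)\sqrt{\tau_j}
         =\frac{2\sqrt{\tau V(P)}}{1+2\tau}.
  $$
Thus $E_*-E(R)\ge\min\{c,\;2\sqrt{(1-\epsilon)\tau V}/(1+2\tau)\}$ for small $R$.
Since $\epsilon$ is arbitrary, this proves \eqref{eq:nndV}.
\end{proof}

{\em Remarks.} 1. If a nonnegative definite channel is also pairwise reversible,
then Section~\ref{sect:pairs} is not needed, and Theorem~\ref{thm:nnd} follows
from linear programming bounds for products of spheres. What is new here is that
reversibility can be dropped. For the BSC, $V=E_*^2$, and \eqref{eq:nndV} has the
same leading term as the bound of \cite{mce77a}. For the ternary channel of
Section~\ref{sect:intro}, $V=E_*^2/2$.

2. The order $\sqrt{R/\ln(1/R)}$ is also obtained for every channel with at most
four inputs. Indeed, a copositive matrix of order $q\le4$ is the sum of a PSD
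matrix and a nonnegative matrix \cite{dia62}. Moving the diagonal of the second
term into the first, we get unit vectors $s_a\in\reals^q$ with
$M(a,b)\ge\langle s_a,s_b\rangle$. Map $x$ to
$n^{-1/2}(s_{x_1},\dots,s_{x_n})\in S^{qn-1}$. Theorem~\ref{thm:pairs} with $r=1$
and $\beta=1$, and with the polynomial $G$ taken in dimension $qn$, then gives
$E(R)\le E_*(1-\sigma(\tau))$ for $R>q\psi(\tau)$. We do not know whether this
order holds for all channels.

3. Removing the logarithm from \eqref{eq:main} altogether would solve a well-known
problem even for the BSC. By the union bound, binary codes of rate $R$ and
relative distance $1/2-\epsilon$ give $E(R)\ge E_*(1-2\epsilon)-R$. An estimate
$E_*-E(R)\ge c\sqrt R$ would therefore show that such codes have rate
$O(\epsilon^2)$. To our knowledge this is open, and it cannot be proved with
Delsarte's linear program \cite{nav05}.

\end{document}
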